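\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[a4paper,margin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\newcommand{\mb}{\mathbb}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dif}{\,\mathrm{d}}

\begin{document}

\title{Power growth of Siegel Hecke eigenforms on compact sets}
\author{Claude}
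\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $n$ be even, and let $\Gamma$ be the Siegel modular group of degree $n$ or a member of an infinite family of cocompact arithmetic subgroups of $\Sp_n(\mb R)$. Let $U$ be any non-empty open subset of the Siegel upper half-space. We show that for every large even weight $\kappa$ there is a Hecke eigenform $f\in\mc S_\kappa^n(\Gamma)$ of Petersson norm one such that $\sup_{U}\det(Y)^\kappa|f(Z)|^2\geq c\,\kappa^{n^2/8}$. Thus the bound $O(\kappa^{\ve})$ on compact sets, which is expected in degree one, is false in every even degree. For comparison, the sum of these quantities over a whole orthonormal basis is $O(\kappa^{n(n+1)/2})$ on compact sets. The eigenforms are lifts, and they are large along a Lagrangian submanifold attached to $\Sp_{n/2}(\mb C)$. The proof combines the Bergman kernel with Arthur's classification.
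\end{abstract}

\section{Introduction}

A sup-norm bound for the sum of squares over an orthonormal basis also bounds every member of the basis. The sup-norm problem asks how much is lost in this step when the basis consists of Hecke eigenforms. On compact parts of arithmetic surfaces, the conjecture of Iwaniec and Sarnak \cite{IS} says that everything is lost: an individual eigenform should grow more slowly than any power of its eigenvalue.

Rudnick and Sarnak \cite{RS} found that this fails on certain hyperbolic $3$-manifolds (see also \cite{Mil}). Brumley and Marshall \cite{BM} extended their result to Maass forms on a large class of groups that are not split over $\mb R$. In these works the large values come from periods over a subgroup that is compact at infinity, that is, from finite sums of point evaluations. This mechanism gives no power growth for the split group $\Sp_n(\mb R)$. We show that holomorphic Siegel cusp forms nevertheless grow like a power of the weight, with an exponent that is quadratic in the degree.

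\subsection{Sup-norms on $\mb H$}

Let $\{f_j\}$ be an orthonormal basis of the cusp forms of weight $\kappa$ for a cofinite Fuchsian group. Friedman, Jorgenson and Kramer \cite{FJK} proved that $\sum_j y^\kappa|f_j(z)|^2$ is $O(\kappa)$ if the group is cocompact and $O(\kappa^{3/2})$ in general. For a single normalized Hecke eigenform on the modular surface, Xia \cite{Xia} showed that the supremum of $y^\kappa|f(z)|^2$ is $\kappa^{1/2+o(1)}$. This growth is caused by the first Fourier coefficient at height $y\asymp\kappa$. On compact quotients attached to quaternion algebras, Khayutin and Steiner \cite{KS} proved the upper bound $O(\kappa^{1/2+\ve})$. On a fixed compact set the truth is expected to be $O(\kappa^\ve)$.

\subsection{Sup-norms on $\mb H_n$}

Now let $\{f_j\}$ be an orthonormal basis of the space $\mc S_\kappa^n(\Gamma)$ of Siegel cusp forms of degree $n$ and weight $\kappa$, and put
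\[
S_\kappa^\Gamma(Z):=\sum_j\det(Y)^\kappa|f_j(Z)|^2\qquad(Z=X+iY\in\mb H_n).
\]
This quantity is $O(\kappa^{n(n+1)/2})$ on compact sets and $O(\kappa^{3n(n+1)/4})$ globally. We refer to Kramer and Mandal \cite{KM}, whose paper is our starting point, and to \cite{CL,DK,Das}.

Much less is known about individual eigenforms. Blomer \cite{Blo} obtained lower bounds for the global sup-norm of Ikeda lifts and conjectured its size in general. As in degree one, these large values come from a Fourier coefficient and are detected high in the cusp. Upper bounds in degree two are given in \cite{Blo,DK,CMS}.

Since $\dim\mc S_\kappa^n(\Gamma)\asymp\kappa^{n(n+1)/2}$, the average term of $S^\Gamma_\kappa(Z)$ is bounded on a compact set $\Omega$. The analogue of the conjecture of Iwaniec and Sarnak is therefore that every normalized Hecke eigenform satisfies
\begin{equation}\label{conj}
\sup_{Z\in\Omega}\det(Y)^\kappa|f(Z)|^2\ll_{\Omega,\ve}\kappa^\ve .
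\end{equation}

\subsection{Statement of results}

In Section \ref{SEC groups} we attach to every totally real field $F$ of odd degree an arithmetic subgroup $\Gamma$ of $\Sp_n(\mb R)$. It is the Siegel modular group $\Gamma_n=\Sp_n(\mb Z)$ if $F=\mb Q$, and it is cocompact otherwise. Our main result disproves \eqref{conj} for all these groups when $n$ is even.

\begin{theorem}\label{main}
Let $n\geq2$ be even, let $\Gamma$ be one of these groups, and let $U\subset\mb H_n$ be non-empty, open and relatively compact. There is a constant $c=c(\Gamma,U)>0$ such that for every sufficiently large even $\kappa$ some Hecke eigenform $f\in\mc S_\kappa^n(\Gamma)$ of Petersson norm one satisfies
\[
\sup_{Z\in U}\det(Y)^\kappa|f(Z)|^2\geq c\,\kappa^{n^2/8}.
\]
The same form satisfies
\[
\big\|\det(Y)^{\kappa/2}f\big\|_{L^p(U)}\geq c\,\kappa^{\frac{n^2}{16}-\frac{n(n+1)}{4p}}\qquad(1\leq p<\infty).
\]
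In particular, its $L^p$-norm on $U$ grows like a power of $\kappa$ for every $p>4+4/n$.
\end{theorem}

As $n$ grows, the exponent $n^2/8$ is asymptotically one quarter of the exponent $n(n+1)/2$ of the whole sum $S_\kappa^\Gamma$. So the average bound gives the right order of magnitude in $n$ for the largest individual exponent. We deduce Theorem \ref{main} from a lower bound on average over a thin space of lifts.

\begin{theorem}\label{average}
Under the same assumptions, $\mc S_\kappa^n(\Gamma)$ has a subspace $\mc L_\kappa$ which is a sum of $O(\kappa^{n(n+2)/8})$ Hecke eigenspaces, and whose orthonormal bases $\{f_j\}$ satisfy
\[
\sup_{Z\in U}\sum_j\det(Y)^\kappa|f_j(Z)|^2\geq c\,\kappa^{n(n+1)/4}
\]
for all sufficiently large even $\kappa$.
\end{theorem}

The eigenforms in $\mc L_\kappa$ have non-tempered Arthur parameters. Our results therefore leave \eqref{conj} open for forms of general type. We do not treat odd degrees, and we do not claim that $n^2/8$ is optimal.

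The proofs use the endoscopic classification of Arthur \cite{Art} and, for $F\neq\mb Q$, its extension by Ta\"ibi \cite{Tai2}. They inherit the dependence of these works on the twisted weighted fundamental lemma (see \cite{AGIKMS}). For $\Gamma=\Sp_2(\mb Z)$ the classification is not needed, as we explain in Remark \ref{degree two}.

\subsection{Strategy of the proof}

As in \cite{RS}, we look for a period which is large on average but is carried by few eigenforms. Write $n=2m$ and $N=n(n+1)/2$. The group $\Sp_m(\mb C)$ has an orbit $L\subset\mb H_n$ of real dimension $N$, on which the Bergman kernel of $\mb H_n$ does not oscillate. If $\mc P(f)$ denotes the integral of $\det(Y)^{\kappa/2}f$ over a small piece of $L$, it follows that
\[
\sum_j|\mc P(f_j)|^2\asymp\kappa^{N/2}.
\]
Asymptotics of this kind, for Lagrangians satisfying the Bohr--Sommerfeld condition, go back to Borthwick, Paul and Uribe \cite{BPU}.

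We then insert Hecke operators at one prime $\p$, chosen so that the rational form of $\Sp_m(\mb C)$ becomes $\Sp_m\times\Sp_m$ over $F_\p$. In the limit $\kappa\to\infty$, the distribution of Satake parameters weighted by $|\mc P(f_j)|^2$ dominates a spectral measure of the symmetric space $(\Sp_m\times\Sp_m)\backslash\Sp_n$. This step uses only a compact piece of $L$, so no estimates near the cusps are required.

The Satake parameters in the spectrum of this symmetric space occur in pairs whose real parts differ by one. This forces the Arthur parameter of a contributing eigenform to be built from cusp forms of total degree at most $n+1$, rather than $2n+1$. There are only $O(\kappa^{m(m+1)/2})$ such parameters, and
\[
\frac N2-\frac{m(m+1)}2=\frac{n^2}8 .
\]

Several ingredients have precedents. For $n=2$ the submanifold $L$ is hyperbolic $3$-space, and the relation between its complete periods and Saito--Kurokawa lifts goes back to Oda \cite{Oda}. Representations distinguished by $\Sp_m\times\Sp_m$ were studied by Lapid and Offen \cite{LO}, and the unramified spectrum of a general spherical variety by Sakellaridis \cite{Sak}. Counting non-tempered forms through their Arthur parameters is familiar from the level aspect, for example from \cite{MS}.

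\subsection{Brief outline of the paper}

Section 2 fixes the groups and recalls the Bergman kernel, Satake parameters and Arthur parameters. In Section 3 we construct the Lagrangian period and study the Satake parameters on which it is concentrated. In Section 4 we count the corresponding eigenforms and prove the two theorems.

\section{Background on Siegel modular forms}

Throughout, $n=2m$ and $\kappa$ are even, $\kappa\geq2n+2$, and $N=n(n+1)/2$. Implied constants may depend on all the data except $\kappa$ and the cusp form.

\subsection{Siegel upper half-space}

Let $J_n=\left(\begin{smallmatrix}0&1_n\\-1_n&0\end{smallmatrix}\right)$, and let $\Sp_n$ be the group of $(2n\times2n)$-matrices $g$ with $g^tJ_ng=J_n$. The space $\mb H_n$ consists of the symmetric matrices $Z=X+iY$ with $Y>0$. It has complex dimension $N$ and carries the metric $\tr(Y^{-1}\mathrm dZ\,Y^{-1}\mathrm d\overline Z)$. An element $g=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)\in\Sp_n(\mb R)$ acts isometrically by $gZ=(AZ+B)(CZ+D)^{-1}$. We put
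\[
j(g,Z):=\frac{\det(CZ+D)}{|\det(CZ+D)|},\qquad
b(Z,W):=\frac{\det(\im Z)^{1/2}\det(\im W)^{1/2}}{\det\big((Z-\overline W)/2i\big)} .
\]
The absolute value of $b$ is invariant under $\Sp_n(\mb R)$. Every pair of points can be moved to $\big(i1_n,\,i\,\mathrm{diag}(e^{2r_1},\dots,e^{2r_n})\big)$, where $|b|=\prod_l\cosh(r_l)^{-1}$ and $\dist^2=4\sum_l r_l^2$. Hence $|b|\leq\vartheta<1$ when $\dist(Z,W)\geq1$, and
\begin{equation}\label{gauss}
|b(Z,W)|=\exp\Big(-\tfrac18\dist(Z,W)^2+O\big(\dist(Z,W)^4\big)\Big).
\end{equation}

\subsection{Arithmetic subgroups}\label{SEC groups}

Let $F$ be a totally real field of odd degree with a distinguished real place $v_0$. Let $Q$ be the quaternion algebra over $F$ ramified exactly at the real places other than $v_0$, and let $\mc O\subset Q$ be a maximal order. For $g\in M_n(Q)$ let $g^*$ denote the conjugate transpose. We define an $F$-group $G$ and a subgroup $\Gamma$ by
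\[
G(F):=\{g\in M_n(Q)\mid g^*g=1\},\qquad\Gamma:=G(F)\cap M_n(\mc O).
\]
Then $G(F_{v_0})\cong\Sp_n(\mb R)$, and $G$ is compact at the other real places. At a finite place $\p$ we have $G_\p:=G(F_\p)\cong\Sp_n(F_\p)$, and $K_\p:=G_\p\cap M_n(\mc O_\p)$ corresponds to the group of integral points.

We regard $\Gamma$ as a lattice in $\Sp_n(\mb R)$. For $F=\mb Q$ it is $\Sp_n(\mb Z)$. For $F\neq\mb Q$ it is cocompact, because $G$ is anisotropic.

\subsection{Cusp forms and the Bergman kernel}

For cocompact $\Gamma$, the space $\mc S_\kappa^n(\Gamma)$ consists of all holomorphic forms of weight $\kappa$. We identify $f\in\mc S^n_\kappa(\Gamma)$ with $\varphi=\det(Y)^{\kappa/2}f$. This function is invariant under $\Gamma$ for the action $(\varphi|g)(Z):=j(g,Z)^{-\kappa}\varphi(gZ)$, and the Petersson norm of $f$ is the $L^2$-norm of $\varphi$ on $\Gamma\backslash\mb H_n$.

\begin{theorem}\label{bergman}
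Let $\{\varphi_j\}$ be an orthonormal basis of $\mc S_\kappa^n(\Gamma)$. Then
\[
\sum_j\varphi_j(Z)\overline{\varphi_j(W)}=a_\kappa\sum_{\gamma\in\Gamma}j(\gamma,Z)^{-\kappa}\,b(\gamma Z,W)^\kappa ,
\]
where $a_\kappa/\kappa^N$ tends to a positive limit. For $\kappa>2n$ the series of absolute values converges locally uniformly.
\end{theorem}

\begin{proof}
See \cite{God}, and \cite[Section 6]{Kli} for the modular group.
\end{proof}

\subsection{Hecke operators and Satake parameters}

Let $\p$ be a finite place with residue field of order $q$. Let $\mc H_\p$ be the convolution algebra of real-valued, compactly supported, $K_\p$-bi-invariant functions on $G_\p$, where $K_\p$ has volume one. Its elements satisfy $T(g^{-1})=T(g)$.

Let $\Gamma[1/\p]$ be the group of elements of $G(F)$ that lie in $K_{\mf q}$ for all $\mf q\neq\p$. By strong approximation it is dense in $G_\p$. The algebra $\mc H_\p$ acts on $\mc S_\kappa^n(\Gamma)$ by the self-adjoint operators
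\[
T\varphi:=\sum_{\gamma\in\Gamma\backslash\Gamma[1/\p]}T(\gamma)\,\varphi|\gamma .
\]
A \emph{Hecke eigenform} is a joint eigenvector of all the $\mc H_\p$. For $\Gamma=\Gamma_n$ the joint eigenspaces are one-dimensional (see \cite[Section 8.5]{ChL} and \cite{Ato}), so such a form is also an eigenvector of the classical operators attached to similitudes.

For $s\in\mb C^n$ let $\pi(s)$ be the principal series of $G_\p$ obtained by normalized induction from the character $\prod_i|t_i|^{s_i}$ of the diagonal torus. Let $\widehat T(s)$ be the eigenvalue of $T\in\mc H_\p$ on its $K_\p$-fixed vector. Every character of $\mc H_\p$ has the form $T\mapsto\widehat T(s)$. The \emph{Satake parameter} $s$ is unique up to signed permutations and translations by $(2\pi i/\log q)\mb Z^n$.

Let $\mc X$ be the set of Satake parameters such that $\widehat T(s)$ is real and $|\widehat T(s)|\leq\|T\|_{L^1}$ for all $T\in\mc H_\p$. This is a compact space, and it contains the spectrum of $\mc H_\p$ on the $K_\p$-fixed vectors of any unitary representation. By the Stone--Weierstrass theorem, the functions $\widehat T$ are dense in $C(\mc X,\mb R)$. We write $s_\p(\varphi)\in\mc X$ for the Satake parameter of an eigenform $\varphi$.

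\subsection{Arthur parameters}

A Hecke eigenform gives rise to a discrete automorphic representation of $G$ which is unramified at all finite places. At $v_0$ it is a holomorphic discrete series, and at the other real places it is trivial. In the standard representation of the dual group $\SO_{2n+1}(\mb C)$, its infinitesimal character has the eigenvalues
\begin{equation}\label{infchar}
0,\pm(\kappa-1),\dots,\pm(\kappa-n)\quad\text{at }v_0,\qquad\quad 0,\pm1,\dots,\pm n\quad\text{at the other real places}.
\end{equation}

\begin{theorem}\label{arthur}
To every Hecke eigenform $\varphi$ there is attached a formal sum
\[
\psi=\tau_1[d_1]\boxplus\dots\boxplus\tau_t[d_t],\qquad\sum_ia_id_i=2n+1,
\]
where $\tau_i$ is a self-dual unitary cuspidal representation of $\GL_{a_i}(\mb A_F)$, unramified at all finite places. Let $l$ run through $\frac{d_i-1}2,\frac{d_i-3}2,\dots,\frac{1-d_i}2$. Then the following hold.
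\begin{itemize}
\item[(i)] For every finite place $\p$ and $s=s_\p(\varphi)$, the multiset $\{1,q^{\pm s_1},\dots,q^{\pm s_n}\}$ consists of the numbers $\alpha q^{l}$, where $1\leq i\leq t$ and $\alpha$ runs through the Satake eigenvalues of $\tau_{i,\p}$.
\item[(ii)] For every real place $v$, the multiset \eqref{infchar} consists of the numbers $w+l$, where $1\leq i\leq t$ and $w$ runs through the eigenvalues of the infinitesimal character of $\tau_{i,v}$.
\end{itemize}
\end{theorem}

\begin{proof}
See \cite[Theorem 1.5.2]{Art} for $F=\mb Q$. For the other fields see \cite{Tai2}, which applies because $G$ is split at all finite places and \eqref{infchar} is algebraic and regular. For the formulation in level one see \cite[Chapter 8]{ChL} and \cite[Section 4]{Tai1}.
\end{proof}

By (i), the parameter $\psi$ determines all Hecke eigenvalues of $\varphi$. We also need the bound of Luo, Rudnick and Sarnak \cite{LRS}, which gives
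\begin{equation}\label{lrs}
\big|\log_q|\alpha|\big|\leq\tfrac12-\eta,\qquad\eta:=\frac1{(2n+1)^2+1},
\end{equation}
for all the Satake eigenvalues $\alpha$ in (i).

\begin{definition}
We call $\psi$ \emph{small} if $a_1+\dots+a_t\leq n+1$. We let $\mc L_\kappa\subset\mc S_\kappa^n(\Gamma)$ be the span of the Hecke eigenforms with small parameter.
\end{definition}

The basic example of a small parameter is $\tau[2]\boxplus1[1]$ with $\tau$ cuspidal on $\GL_n$. For $n=2$ this is the parameter of a Saito--Kurokawa lift.

\section{Construction of the Lagrangian period}

We first describe the submanifold $L$ and give it a rational structure. We then compute the limiting distribution of Satake parameters weighted by periods over $L$, and compare it with a spectral measure on a $\p$-adic symmetric space.

\subsection{The Lagrangian submanifold}

Put $I:=\mathrm{diag}(J_m,-J_m)$. Then $I^2=-1$ and $I^tJ_nI=-J_n$, so $I$ is self-adjoint for the symplectic form. It defines an antiholomorphic isometric involution of $\mb H_n$,
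\[
\iota(Z):=-J_m\overline ZJ_m^{-1},\qquad\text{with}\quad\iota(gZ)=(IgI^{-1})\,\iota(Z)\quad(g\in\Sp_n(\mb R)).
\]
Its fixed locus is the totally geodesic submanifold
\[
L:=\{X+iY\in\mb H_n\mid J_mXJ_m^{-1}=-X,\ \ J_mYJ_m^{-1}=Y\}.
\]
The two conditions define complementary subspaces of the real symmetric matrices. Hence $L$ is a convex open subset of a real form of the space of complex symmetric matrices, and $\dim_{\mb R}L=N$. We give $L$ its Riemannian measure and put
\[
H_\infty:=\{g\in\Sp_n(\mb R)\mid gIg^{-1}=\pm I\}.
\]

\begin{lemma}\label{lagrangian}
\begin{itemize}
\item[(i)] The group $H_\infty$ preserves $L$ and acts transitively on it.
\item[(ii)] If $g\in\Sp_n(\mb R)$ is not in $H_\infty$, then $gZ\notin L$ for almost all $Z\in L$.
\item[(iii)] For $h\in H_\infty$ and $Z,W\in L$ we have $j(h,Z)^\kappa=1$ and $b(Z,W)^\kappa=|b(Z,W)|^\kappa$.
\end{itemize}
\end{lemma}

\begin{proof}
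(i) Elements of $H_\infty$ commute with $\iota$, so they preserve $L$. Every point of $\mb H_n$ is uniquely of the form $\exp(S)\,i1_n$ with $S\in\mf{sp}_n(\mb R)$ symmetric. Since $I$ is orthogonal and $i1_n\in L$, this point lies in $L$ exactly when $S$ commutes with $I$.

(ii) Suppose that $gZ\in L$ on a subset of $L$ of positive measure. The holomorphic maps $\iota g\iota$ and $g$ agree on that subset. By real-analyticity they agree on $L$, and therefore on $\mb H_n$. Thus $IgI^{-1}=\pm g$.

(iii) Write $J(g,Z)=\det(CZ+D)$. The cocycle relation also holds for similitudes, and $J(\pm I,\cdot)=1$ because $n$ is even. Since $Ih=\pm hI$ and $I\overline Z=Z$, we obtain
\[
\overline{J(h,Z)}=J(Ih,\overline Z)=J(\pm hI,\overline Z)=J(h,Z).
\]
Hence $j(h,Z)=\pm1$. Next, the complex conjugate of $(Z-\overline W)/2i$ is $J_m^{-1}\big((Z-\overline W)/2i\big)J_m$, so $b(Z,W)$ is real. Both claims follow as $\kappa$ is even.
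\end{proof}

\subsection{The rational structure}\label{SEC rational}

Choose $\beta\in Q^\times$ whose reduced norm $\delta$ is negative at $v_0$, and put
\[
\xi:=\begin{pmatrix}0&\beta1_m\\ \overline\beta1_m&0\end{pmatrix}\in M_n(Q).
\]
Then $\xi^*=\xi$, $\xi^2=\delta$, and $\xi$ has reduced trace zero.

At $v_0$, the matrix $I'=\xi/\sqrt{|\delta|}$ is a complex structure on $\mb R^{2n}$ which is self-adjoint for the symplectic form $\omega$. Then $\omega(x,y)-i\omega(I'x,y)$ is a complex symplectic form on $(\mb R^{2n},I')$. All complex symplectic spaces of dimension $n$ are isomorphic, so $I'=g_0Ig_0^{-1}$ for some $g_0\in\Sp_n(\mb R)$.

The group $G(F)$ is dense in $\Sp_n(\mb R)$. After conjugating $\xi$ by an element of $G(F)$, we may therefore assume that $g_0L$ meets $U$. We now conjugate the identification $G(F_{v_0})\cong\Sp_n(\mb R)$ by $g_0$. This replaces $\varphi$ by $\varphi|g_0$ and $U$ by $g_0^{-1}U$, which does not affect our theorems. So from now on
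\[
\xi=\sqrt{|\delta|}\,I\ \text{ at }v_0,\qquad L\cap U\neq\emptyset .
\]

Let $H\subset G$ be the $F$-subgroup defined by $g\xi g^{-1}=\pm\xi$, so that $H(F_{v_0})=H_\infty$. We fix a finite place $\p$ at which $\delta$ is a square, and write $K=K_\p$ and $H_\p=H(F_\p)$. The element
\[
\sigma:=\xi/\sqrt\delta\in G_\p
\]
is an involution of trace zero. Its centralizer $H_\p^\circ\subset H_\p$ is isomorphic to $\Sp_m(F_\p)\times\Sp_m(F_\p)$. In particular, the identity component of $H$ is semisimple. By \cite{Bor1}, the group
\[
\Delta:=H(F)\cap\Gamma[1/\p]=H_\infty\cap\Gamma[1/\p]
\]
is a lattice in $H_\infty\times H_\p$. By Lemma \ref{lagrangian}(i), the quotient $\Delta\backslash(L\times H_\p)$ then has finite volume $V$.

\subsection{The limit formula}

Fix a continuous function $\chi\geq0$ on $L$, with compact support in $L\cap U$ and with integral one. Define
\[
\mc P(\varphi):=\int_L\chi(Z)\varphi(Z)\dif Z .
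\]
For an orthonormal basis $\{\varphi_j\}$ of $\mc S_\kappa^n(\Gamma)$ consisting of Hecke eigenforms, let $\mu_\kappa$ be the measure on $\mc X$ given by
\[
\int_{\mc X}\Phi\dif\mu_\kappa:=\kappa^{-N/2}\sum_j|\mc P(\varphi_j)|^2\,\Phi\big(s_\p(\varphi_j)\big).
\]

\begin{proposition}\label{limit}
There is a constant $c_0>0$ such that, for every $T\in\mc H_\p$,
\[
\lim_{\kappa\to\infty}\int_{\mc X}\widehat T\dif\mu_\kappa=c_0\Lambda(T),\qquad\text{where}\quad\Lambda(T):=\sum_{h\in\Delta}T(h)\int_L\chi(Z)\chi(hZ)\dif Z .
\]
\end{proposition}

\begin{proof}
Apply $T$ in the variable $Z$ to the formula of Theorem \ref{bergman} and integrate against $\chi(Z)\chi(W)$. This gives
\[
\int_{\mc X}\widehat T\dif\mu_\kappa=\frac{a_\kappa}{\kappa^N}\sum_{\gamma\in\Gamma[1/\p]}T(\gamma)E_\kappa(\gamma),
\]
where
\[
E_\kappa(\gamma):=\kappa^{N/2}\int_L\int_L\chi(Z)\chi(W)\,j(\gamma,Z)^{-\kappa}\,b(\gamma Z,W)^\kappa\dif W\dif Z .
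\]
The sum runs over finitely many cosets $\Gamma\gamma$. All but finitely many of its terms have $\dist(\gamma Z,W)\geq1$ for all $Z,W$ in the support of $\chi$. In these terms $|b|^\kappa\leq\vartheta^{\kappa-2n-2}|b|^{2n+2}$. By the convergence in weight $2n+2$, they contribute $O(\kappa^{N/2}\vartheta^\kappa)$ in total, and they do not contribute to $\Lambda(T)$. It remains to find the limit of $E_\kappa(\gamma)$ for fixed $\gamma$.

On compact sets, $|b|\leq\exp(-c\dist^2)$ for some $c>0$. Hence
\[
\kappa^{N/2}\int_L\chi(W)\,|b(Z',W)|^\kappa\dif W
\]
is bounded, uniformly in $\kappa$ and for $Z'$ in a compact subset of $\mb H_n$. It tends to $0$ if $Z'\notin L$. If $Z'\in L$, it tends to $(8\pi)^{N/2}\chi(Z')$ by \eqref{gauss} and Laplace's method.

We now use dominated convergence in $Z$. If $\gamma\notin\Delta$, then Lemma \ref{lagrangian}(ii) gives $E_\kappa(\gamma)\to0$. If $\gamma\in\Delta$, then the integrand equals its absolute value by Lemma \ref{lagrangian}(iii), and $E_\kappa(\gamma)\to(8\pi)^{N/2}\int_L\chi(Z)\chi(\gamma Z)\dif Z$.
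\end{proof}

For $R\in\mc H_\p$ put $R^H(g):=\int_{H_\p}R(hg)\dif h$. This is a $K$-fixed vector in the unitary representation $L^2(H_\p\backslash G_\p)$. Let $e\neq0$ be the vector obtained in this way from the characteristic function of $K$. Then $R^H=Re$. Let $\nu$ be the spectral measure of $e$, that is, the non-zero positive measure on $\mc X$ with
\[
\langle Te,e\rangle=\int_{\mc X}\widehat T\dif\nu\qquad(T\in\mc H_\p).
\]

\begin{proposition}\label{domination}
For every continuous function $\Phi\geq0$ on $\mc X$ we have
\[
\liminf_{\kappa\to\infty}\int_{\mc X}\Phi\dif\mu_\kappa\geq\frac{c_0}V\int_{\mc X}\Phi\dif\nu .
\]
\end{proposition}

\begin{proof}
By Proposition \ref{limit}, the total masses of the $\mu_\kappa$ are bounded. Approximating $\sqrt\Phi$ uniformly, we may assume that $\Phi=\widehat R^{\,2}$ with $R\in\mc H_\p$. Consider the function
\[
\Psi(Z,g):=\sum_{h\in\Delta}\chi(hZ)R(hg)\qquad\text{on }\Delta\backslash(L\times G_\p).
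\]
Since $\int_{G_\p}R(g)R(hg)\dif g=(R*R)(h)$, unfolding gives $\|\Psi\|^2=\Lambda(R*R)$. Unfolding again gives
\[
\int_{\Delta\backslash(L\times H_\p)}\Psi(Z,hg)\dif Z\dif h=R^H(g).
\]
We integrate in stages and apply the Cauchy--Schwarz inequality to the inner integral:
\[
\Lambda(R*R)=\int_{H_\p\backslash G_\p}\int_{\Delta\backslash(L\times H_\p)}\Psi(Z,hg)^2\dif Z\dif h\dif g\geq\frac1V\|R^H\|^2=\frac1V\int_{\mc X}\widehat R^{\,2}\dif\nu .
\]
The claim follows from Proposition \ref{limit} with $T=R*R$.
\end{proof}

\subsection{The spectrum of $H_\p\backslash G_\p$}

We call a Satake parameter $s$ \emph{paired} if the $2n$ real numbers $\pm\re s_1,\dots,\pm\re s_n$ can be divided into $n$ pairs, each of the form $\{y,y+1\}$. The next result is in the spirit of \cite{LO,Sak}. We give a direct proof of what we need.

\begin{proposition}\label{paired}
With respect to $\nu$, almost every $s\in\mc X$ is paired.
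\end{proposition}

\begin{proof}
\emph{Step 1: an invariant functional.} For each $z$ in the countable set $H_\p\backslash G_\p/K$, evaluation at $z$ is a bounded functional on the $K$-fixed vectors of $L^2(H_\p\backslash G_\p)$. By the spectral theorem, there is a function $s\mapsto u_s(z)$ in $L^2(\nu)$ such that
\[
(Te)(z)=\int_{\mc X}\widehat T(s)\,u_s(z)\dif\nu(s)\qquad(T\in\mc H_\p).
\]
At the trivial double coset this function is a non-zero constant. Replacing $T$ by $T'*T$ and using the density of the $\widehat T$, we see that $T'u_s=\widehat{T'}(s)u_s$ for all $T'\in\mc H_\p$ and almost all $s$.

Fix such an $s$. Under right translation, $u_s$ generates a smooth representation of $G_\p$ on which the Bernstein centre acts as on $\pi(s)$. By \cite{Ber}, this representation has finite length, and its irreducible subquotients are subquotients of $\pi(s)$. Choose an irreducible subrepresentation. Evaluation at the identity is a non-zero $H_\p^\circ$-invariant functional on it. Every irreducible subquotient of $\pi(s)$ is a quotient of $\pi(ws)$ for some element $w$ of the Weyl group. Replacing $s$ by $ws$, we conclude that $\pi(s)$ has a non-zero $H_\p^\circ$-invariant functional.

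\emph{Step 2: the condition on an orbit.} Let $\theta$ be conjugation by $\sigma$. The group $H_\p^\circ$ has finitely many orbits on the flag variety, and every Borel subgroup of $G_\p$ contains a $\theta$-stable maximal split torus \cite{HW}. Filter $\pi(s)$ by these orbits as in \cite{BZ}. One of the graded pieces must carry an invariant functional. So there is a Borel subgroup $B$, with $\theta$-stable maximal split torus $A$, such that the inducing character $\chi_s$, transported to $B$, satisfies
\[
\chi_s\,\delta_B^{1/2}=\delta_{B\cap H^\circ_\p}\qquad\text{on }B\cap H_\p^\circ .
\]
Here $\delta_B$ and $\delta_{B\cap H^\circ_\p}$ are the modulus characters.

Write $x=\re s$. Let $\mf n$ be the nilradical of the Lie algebra of $B$, and let $\mf h$ be the Lie algebra of $H_\p^\circ$. For every $\theta$-fixed cocharacter $\lambda$ of $A$ we obtain
\[
\langle x,\lambda\rangle=\tr(\lambda\,|\,\mf n\cap\mf h)-\frac12\sum_{\alpha>0}\langle\alpha,\lambda\rangle .
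\]
Roots $\alpha>0$ with $\theta\alpha<0$ do not contribute to $\mf n\cap\mf h$, and they cancel in the sum under $\alpha\mapsto-\theta\alpha$. A pair of distinct positive roots $\alpha,\theta\alpha$ contributes $\langle\alpha,\lambda\rangle$ to each of the two terms. Only the fixed roots remain, and
\begin{equation}\label{orbit}
\langle x,\lambda\rangle=\frac12\sum_{\alpha>0,\ \theta\alpha=\alpha}\ve_\alpha\langle\alpha,\lambda\rangle,
\end{equation}
where $\ve_\alpha=\pm1$ is the eigenvalue of $\theta$ on the root space of $\alpha$.

\emph{Step 3: the fixed roots.} Let $\pm e_1,\dots,\pm e_n$ be the weights of $A$ on $F_\p^{2n}$, with weight vectors $v_{\pm i}$. Number them so that the positive roots are $2e_i$ and $e_i\pm e_k$ with $i<k$. The Lie algebra of $G_\p$ is the symmetric square of $F_\p^{2n}$, so each root vector is a product of two weight vectors.

The involution $\sigma$ permutes the weight lines. It cannot interchange the lines of $v_i$ and $v_{-i}$, because $\omega(v,\sigma v)=0$ for all $v$. So for each index $i$ there are two possibilities.

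First, suppose that $\theta e_i=\zeta e_k$ with $k\neq i$ and $\zeta=\pm1$. Take $\lambda=e_i^\vee+\zeta e_k^\vee$. The only fixed roots not orthogonal to $\lambda$ are $\pm(e_i+\zeta e_k)$. So \eqref{orbit} gives $x_i+\zeta x_k=\pm1$. Hence $\{x_i,-\zeta x_k\}$ and $\{-x_i,\zeta x_k\}$ are two pairs of the required form.

Second, let $M$ be the set of indices with $\theta e_i=e_i$. For $i\in M$ we have $\sigma v_{\pm i}=\ve_iv_{\pm i}$ with $\ve_i=\pm1$. As $\sigma$ has trace zero, $\sum_{i\in M}\ve_i=0$. For $i,k\in M$, the roots $e_i\pm e_k$ have sign $\ve_i\ve_k$, and the root $2e_i$ has sign $1$. Taking $\lambda=e_i^\vee$ in \eqref{orbit} gives
\[
x_i=1+\ve_i\sum_{k\in M,\ k>i}\ve_k=\ve_iS_i,\qquad\text{where}\quad S_i:=\sum_{k\in M,\ k\geq i}\ve_k .
\]
Read in decreasing order of $i$, the $S_i$ are the endpoints of the steps of a walk on $\mb Z$ which starts and ends at $0$. For each $y$, such a walk steps from $y$ to $y+1$ as often as from $y+1$ to $y$. Hence the $S_i$ can be divided into pairs $\{y,y+1\}$, and so can the $-S_i$. Since $\{\pm x_i\}=\{\pm S_i\}$, the parameter $s$ is paired.
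\end{proof}

\section{Sup-norm lower bounds}

\subsection{Detecting and counting small parameters}

Let $\rho\colon\mb R\to[0,1]$ be the continuous even function which equals $1$ for $|x|\leq\frac12-\eta$, equals $0$ for $|x|\geq\frac12+\eta$, and is linear in between. It satisfies
\begin{equation}\label{partition}
\rho(y)+\rho(y+1)\leq1\quad(y\in\mb R),\qquad\text{with equality for }-1\leq y\leq0 .
\end{equation}
We define a continuous function on $\mc X$ by
\[
\Xi(s):=1+2\sum_{i=1}^n\rho(\re s_i).
\]

\begin{lemma}\label{detector}
\begin{itemize}
\item[(i)] If $s$ is paired, then $\Xi(s)\leq n+1$.
\item[(ii)] If $\varphi$ is a Hecke eigenform with parameter $\boxplus_i\tau_i[d_i]$, then $\Xi(s_\p(\varphi))=\sum_ia_i$.
\end{itemize}
\end{lemma}

\begin{proof}
The number $\Xi(s)$ is the sum of $\rho$ over the multiset $\{0,\pm\re s_1,\dots,\pm\re s_n\}$. So (i) follows from \eqref{partition}.

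In (ii), Theorem \ref{arthur}(i) and \eqref{lrs} show that this multiset is a union of $\sum_ia_i$ strings
\[
x+\tfrac{d-1}2,\ x+\tfrac{d-3}2,\ \dots,\ x+\tfrac{1-d}2\qquad\text{with }|x|\leq\tfrac12-\eta .
\]
If $d$ is odd, the sum of $\rho$ over the string is $\rho(x)=1$. If $d$ is even, it is $\rho(x-\frac12)+\rho(x+\frac12)=1$.
\end{proof}

\begin{proposition}\label{count}
The Hecke eigenforms in $\mc S_\kappa^n(\Gamma)$ have $O(\kappa^{m(m+1)/2})$ distinct small parameters.
\end{proposition}

\begin{proof}
Fix $a$ and put $r=\lfloor a/2\rfloor$. We claim that $O(\kappa^{r(r+1)/2})$ representations $\tau$ of $\GL_a$ occur in the parameters of weight $\kappa$. The proposition follows from this claim. Indeed, there are $O(1)$ choices for the integers $a_i$ and $d_i$. For a small parameter the numbers $r_i=\lfloor a_i/2\rfloor$ have sum at most $m$, so that $\sum_ir_i(r_i+1)\leq m(m+1)$.

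Suppose that $\tau[d]$ occurs. By Theorem \ref{arthur}(ii), the infinitesimal character of $\tau$ at each real place has distinct eigenvalues in $\frac{d-1}2+\mb Z$. By self-duality they are $\pm w_1,\dots,\pm w_r$, together with $0$ if $a$ is odd. By \eqref{infchar} we may take
\begin{equation}\label{weights}
w_i=\kappa+O(1)\quad\text{at }v_0,\qquad w_i=O(1)\quad\text{at the other real places}.
\end{equation}
So there are $O(1)$ possible infinitesimal characters. The central character $\omega_\tau$ is quadratic and unramified at all finite places, so it too has $O(1)$ possibilities. We fix these data. This already settles the case $a=1$. If $a$ is odd, we twist by $\omega_\tau$ and assume that the central character is trivial.

Either $\tau$ or $\tau\otimes|\det|^{1/2}$ is regular algebraic. By the purity lemma \cite[Lemme 4.9]{Clo}, the Langlands parameter of $\tau$ at a real place is the sum of the distinct irreducible representations induced from $(z/\overline z)^{w_i}$, and of a quadratic character if $a$ is odd.

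By \cite[Theorems 1.4.1, 1.4.2 and 1.5.2]{Art}, $\tau$ is a simple generic parameter for a quasi-split group $G'$. This group is $\Sp_r$, $\SO_{2r+1}$ or $\SO_{2r}^{\omega_\tau}$, and every member of the global packet of $\tau$ occurs in its discrete spectrum. Fix hyperspecial subgroups of $G'$ at all finite places, and choose a member $\pi'$ of the packet which is spherical for them. By the previous paragraph, the real components of $\pi'$ belong to the discrete series. They have the infinitesimal character of an irreducible algebraic representation $E$, for which there are $O(1)$ choices. Distinct $\tau$ give distinct $\pi'$ by strong multiplicity one for $\GL_a$.

The representation $\pi'$ is cuspidal \cite{Wal} and has non-zero relative Lie algebra cohomology with coefficients in $E^\vee$ \cite{BW}. Cuspidal cohomology injects into the cohomology of the locally symmetric space of $G'$ of a fixed neat level \cite{Bor2}. This space has the homotopy type of a finite complex, so its cohomology with coefficients in $E^\vee$ has dimension $O(\dim E)$. Hence there are $O(\dim E)$ possibilities for $\pi'$.

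Finally we apply Weyl's dimension formula and \eqref{weights}. The real places other than $v_0$ contribute bounded factors, and so do the roots $e_i-e_k$ at $v_0$. There are at most $r(r+1)/2$ other positive roots at $v_0$, and each contributes $O(\kappa)$. Thus $\dim E\ll\kappa^{r(r+1)/2}$, which proves the claim.
\end{proof}

\subsection{Lower bounds on average}

\begin{theorem}\label{periods}
Let $\{\varphi_j\}$ be an orthonormal basis of $\mc L_\kappa$. For all sufficiently large even $\kappa$ we have
\[
\sum_j|\mc P(\varphi_j)|^2\gg\kappa^{N/2}.
\]
\end{theorem}

\begin{proof}
The sum does not depend on the basis. Consider the continuous function
\[
\Phi:=\max\big(0,\min(1,\,n+2-\Xi)\big)\qquad\text{on }\mc X .
\]
By Lemma \ref{detector}(ii), $\Phi(s_\p(\varphi))$ is $1$ if the eigenform $\varphi$ has a small parameter, and $0$ otherwise. So the sum equals $\kappa^{N/2}\int\Phi\dif\mu_\kappa$. By Proposition \ref{paired} and Lemma \ref{detector}(i), $\Phi=1$ almost everywhere with respect to $\nu$. Proposition \ref{domination} now gives
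\[
\liminf_{\kappa\to\infty}\int_{\mc X}\Phi\dif\mu_\kappa\geq\frac{c_0}V\,\nu(\mc X)>0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{average}]
The number of eigenspaces in $\mc L_\kappa$ is bounded by Proposition \ref{count}, where $m(m+1)/2=n(n+2)/8$. By the Cauchy--Schwarz inequality,
\[
\sum_j|\mc P(\varphi_j)|^2\leq\int_L\chi(Z)\sum_j|\varphi_j(Z)|^2\dif Z\leq\sup_{Z\in U}\sum_j|\varphi_j(Z)|^2 .
\]
Theorem \ref{periods} completes the proof.
\end{proof}

\subsection{Lower bounds for individual eigenforms}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{periods} and Proposition \ref{count}, there is a single Hecke eigenspace with an orthonormal basis $\{\varphi_j\}$ such that
\[
\sum_j|\mc P(\varphi_j)|^2\gg\kappa^{N/2-m(m+1)/2}=\kappa^{n^2/8}.
\]
Let $\varphi$ be the unit vector proportional to $\sum_j\overline{\mc P(\varphi_j)}\varphi_j$. It is a Hecke eigenform, and $|\mc P(\varphi)|^2$ equals the sum on the left. Therefore
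\begin{equation}\label{final}
\sup_{Z\in U}|\varphi(Z)|\geq\int_L\chi(Z)|\varphi(Z)|\dif Z\gg\kappa^{n^2/16}.
\end{equation}
This is the first assertion.

For the second, let $D(Z)$ be the ball of radius $\kappa^{-1/2}$ about $Z$ in $\mb H_n$. Move $Z$ to the origin of the bounded realization of $\mb H_n$. There $|\varphi|$ is the product of the absolute value of a holomorphic function and of $\det(1_n-\zeta\overline\zeta)^{\kappa/2}$. The latter factor is $\asymp1$ on $D(Z)$, so the mean value inequality gives
\[
|\varphi(Z)|\ll\kappa^N\int_{D(Z)}|\varphi| .
\]
Let $\mc T$ be the union of the balls $D(Z)$ for $Z$ in the support of $\chi$. It has volume $O(\kappa^{-N/2})$ and lies in $U$ for large $\kappa$. A given point lies in $D(Z)$ only for $Z$ in a subset of $L$ of measure $O(\kappa^{-N/2})$. Integrating over $Z$ and using H\"older's inequality, we obtain
\[
\int_L\chi(Z)|\varphi(Z)|\dif Z\ll\kappa^{N/2}\int_{\mc T}|\varphi|\ll\kappa^{N/(2p)}\,\|\varphi\|_{L^p(U)},
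\]
uniformly in $p\geq1$. Together with \eqref{final}, this proves the second assertion.
\end{proof}

\begin{remark}\label{degree two}
For $\Gamma=\Sp_2(\mb Z)$ one can avoid Theorem \ref{arthur} and Proposition \ref{count}. Take $\mc L_\kappa$ to be the space of Saito--Kurokawa lifts, which has dimension $O(\kappa)$ \cite{EZ}. The eigenforms orthogonal to it satisfy the Ramanujan conjecture \cite{Wei}, so they have $\Xi=5$ and $\Phi=0$. The proofs above then apply unchanged. They show that on every open set some normalized Saito--Kurokawa lift satisfies $\sup\det(Y)^{\kappa/2}|f(Z)|\gg\kappa^{1/4}$.
\end{remark}

\end{document}
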